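\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\A{{\mathcal A}}
\def\E{{\mathcal E}}
\def\K{{\mathcal K}}
\def\F{{\mathcal F}}
\def\R{{\mathcal R}}
\def\T{{\mathcal T}}
\def\zz{{\mathbb Z}}
\def\rr{{\mathbb R}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Approximating pressure for isotropic interactions on $\zz^2$]
{Approximating pressure in polynomial time for all isotropic nearest-neighbor interactions on $\zz^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the pressure of every nearest-neighbor interaction on $\zz^2$ which is invariant under the symmetries of the lattice can be approximated to within $\epsilon$, deterministically, in time polynomial in $1/\epsilon$. The finite alphabet, the temperature and the hard constraints are arbitrary, and no mixing, uniqueness or monotonicity is assumed. In particular, the topological entropy of every $\zz^2$ hom-shift is computable in polynomial time. The main step is a universal bound on finite-size effects: for an alphabet of $q$ letters, the pressure per site on a cylinder of even circumference $n$ exceeds the pressure on the plane by at most $8000(\log q)^2/n^2$. The order $n^{-2}$ is optimal.
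\end{abstract}
\maketitle

\section{Introduction}\label{intro}

In dimension one, the topological entropy of a shift of finite type (SFT), and more generally the pressure of a nearest-neighbor (n.n.) interaction on it, is the logarithm of a Perron eigenvalue. In dimension two closed forms are rare, and the natural substitute is an algorithm with a guaranteed error. We say that such an algorithm runs in \emph{polynomial time} if it achieves error $\epsilon$ in time polynomial in $1/\epsilon$. Some hypothesis is needed, since Hochman and Meyerovitch \cite{HM} showed that the entropy of a $\zz^2$-SFT need not be computable at all.

The usual hypothesis is spatial mixing. Pavlov \cite{Pa} gave a polynomial-time algorithm for the entropy of the hard square shift. Marcus and Pavlov \cite{MP} extended it to interactions on strongly irreducible SFTs which satisfy a disagreement percolation condition, by proving that successive differences of strip pressures converge exponentially fast. Gamarnik and Katz \cite{GK} and Marcus and Pavlov \cite{MP2} worked under strong spatial mixing. Adams, Brice\~no, Marcus and Pavlov \cite{ABMP} reached the noncritical ferromagnetic Potts models, and parts of the non-uniqueness regions of the hard-core and Widom--Rowlinson models. Each of these results rests on exponential decay of the influence of suitable boundary conditions. Such decay has to be verified model by model, and it is not available at critical points.

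The classical models just named have something else in common. They are \emph{isotropic}: the constraint and the interaction on an edge depend only on the unordered pair of letters at its ends. The SFTs with this property are the \emph{hom-shifts} \cite{CM}. Friedland \cite{Fr} showed that symmetry makes entropy computable; see also \cite{CW,Bui}. The resulting algorithms take time $e^{O(1/\epsilon)}$, and we know of no faster algorithm in the literature for the whole class.

In this paper we show that isotropy alone gives polynomial time. Theorem~\ref{algorithm} asserts that the pressure $P$ of any isotropic n.n. interaction on $q$ letters, given by rational weights of total length $s$, can be approximated to within $\epsilon$ in deterministic time
\[
s^{O(1)}\,(q/\epsilon)^{O(\log^2 q)}.
\]
The implied constants are absolute. Thus, for a fixed alphabet, one polynomial bound holds over the entire phase diagram, including critical points, coexistence lines and hard-constraint limits.

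The algorithm depends on an estimate which replaces the exponential convergence in \cite{MP}. Let $\lambda_n$ be the Perron eigenvalue of the transfer matrix of the cylinder of circumference $n$. Theorem~\ref{cylinder} asserts that, for every isotropic n.n. interaction and every even $n$,
\begin{equation}\label{intro-bound}
0\le \frac{\log\lambda_n}{n}-P\le \frac{8000(\log q)^2}{n^2}.
\end{equation}
The elementary upper bound is $(\log q)/n$, and that bound is attained by a model which is symmetric in both coordinate axes but not in the diagonals. The order $n^{-2}$ is attained by the critical Ising model. Conformal field theory predicts that at a critical point the middle term is asymptotic to $\pi c/(6n^2)$, where $c$ is the central charge \cite{BCN,Af}. This is known for various solvable models and for small perturbations of the Ising model \cite{GM}. So (\ref{intro-bound}) bounds the effective central charge by a function of the number of microscopic states. It is a lattice counterpart of a consequence of Zamolodchikov's $c$-theorem \cite{Za}, and it does not presuppose a scaling limit.

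Here is the idea of the proof. Surround one face of the lattice by four families of matrices, one for each side, and four further matrices, one for each corner. Reflection in the axes shows that, with suitable normalizations, the resulting trace is at most $e^P$ when the corner matrices are measured in the Schatten $4$-norm. Now change the reciprocal exponents at two opposite corners from $\frac14$ to $\frac14\pm\theta$. One expects this to cost a factor $e^{O(\theta)}$. Because the weight of a face is positive semidefinite across its diagonal, the cost is only $e^{O(\theta^2)}$ (Theorem~\ref{frame}). Passing the defect $\theta=1/n$ from face to face along a row bounds the Schatten $n$-norm of a transfer matrix, and this gives (\ref{intro-bound}).

Several ingredients have earlier sources. The arrangement of side and corner matrices comes from Baxter's corner transfer matrix method \cite{Ba}. The normalization of the side matrices is the norm of Pisier's operator Hilbert space, and the use of complex interpolation is in the spirit of \cite{Pi}. Lemma~\ref{base} is a reflection positivity argument as in \cite{FILS}. The quadratic cost of a change of weights is analogous to the Combes--Thomas estimate \cite{CT}. The algorithm is a variant of the tensor renormalization group \cite{LN,XC}, whose polynomial convergence at criticality has been observed numerically \cite{LE}; for rigorous work on that method away from criticality see \cite{EKR}.

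Section~\ref{defns} contains definitions. Section~\ref{arrays} proves an inequality for matrices, and Section~\ref{face} applies it to a face of the lattice. We prove (\ref{intro-bound}) in Section~\ref{pressure} and give the algorithm in Section~\ref{computability}. Section~\ref{examples} contains examples.

\section{Definitions and preliminaries}\label{defns}

Let $\A$ be an alphabet with $q\ge2$ letters. Throughout,
\[
I=\A\times\A,\qquad \ell=\log|I|=2\log q>1 .
\]

\begin{definition}
Let $\E\subseteq\A^2$ be nonempty and symmetric. The {\rm hom-shift} $X$ defined by $\E$ is the set of $x\in\A^{\zz^2}$ with $(x(u),x(v))\in\E$ for all adjacent sites $u,v$. An {\rm isotropic n.n. interaction} $\Phi$ on $X$ consists of real numbers $\Phi(a)$ for $a\in\A$ and $\Phi(a,b)=\Phi(b,a)$ for $(a,b)\in\E$.
\end{definition}

We encode both $X$ and $\Phi$ in the nonzero, symmetric, nonnegative matrix
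\[
w(a,b)=\begin{cases}\exp\big(-\Phi(a,b)-\tfrac14\Phi(a)-\tfrac14\Phi(b)\big)&\text{if }(a,b)\in\E,\\ 0&\text{otherwise.}\end{cases}
\]
The \emph{weight} of a configuration on a finite graph is the product of $w$ over the edges. Let $F(m,n)$ be the total weight of the configurations on an $m\times n$ rectangle of sites. The \emph{pressure} is
\[
P=\lim_{m,n\to\infty}\frac{\log F(m,n)}{mn}.
\]
This limit exists and is the topological pressure $P_X(f_\Phi)$ of \cite{MP}; see \cite[Chapter 3]{Ru}. When $\Phi=0$ it is the topological entropy $h(X)$.

A face whose corners carry the letters $s_1,s_2,s_3,s_4$, in cyclic order, has weight
\[
\omega(s_1,s_2,s_3,s_4)=\sqrt{w(s_1,s_2)\,w(s_2,s_3)\,w(s_3,s_4)\,w(s_4,s_1)} .
\]
This is invariant under all symmetries of the square. The \emph{cylinder transfer matrix} is the symmetric nonnegative matrix
\[
V_n(x,y)=\prod_{j\in\zz/n\zz}\omega(x_j,x_{j+1},y_{j+1},y_j),\qquad x,y\in\A^{\zz/n\zz}.
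\]
Its Perron eigenvalue $\lambda_n$ is also its operator norm. The partition function of the $m\times n$ torus is $Z(m,n)=\Tr V_n^m=Z(n,m)$.

For a configuration $\delta$ on the perimeter of $[0,a]\times[0,b]$, let $Q_{a,b}(\delta)$ be the sum, over all ways to fill in the interior, of the product of $\omega$ over the $ab$ faces.

The following facts are standard.

\begin{proposition}\label{easy}
For even $m$ and $n$ we have $Z(m,n)\ge e^{mnP}$ and $\lambda_n\ge e^{nP}$. Also $\lambda_n^{1/n}\to e^P$ as $n\to\infty$ through even values.
\end{proposition}

\begin{proof}
Multiplying $w$ by a constant does not affect the claims, so assume $w\le1$. Then $\sum_\delta Q_{a,b}(\delta)\ge F(a+1,b+1)$. Reflecting $\delta$ in the sides of the rectangle gives a configuration on the perimeters of four rectangles which tile the $2a\times2b$ torus. Hence
\[
Z(2a,2b)\ge\max_\delta Q_{a,b}(\delta)^4\ge\big(q^{-2a-2b}F(a+1,b+1)\big)^4 .
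\]
For even $m$ the matrix $V_n^m$ is positive semidefinite, so $Z(2m,n)\le Z(m,n)^2$. The same holds in the other variable. Therefore $Z(m,n)\ge Z(2^km,2^kn)^{1/4^k}$, and letting $k\to\infty$ gives $Z(m,n)\ge e^{mnP}$. Letting $m\to\infty$ gives $\lambda_n\ge e^{nP}$. Finally, $\lambda_n^n\le Z(n,n)\le F(n,n)$.
\end{proof}

We write $\|M\|_p$ for the Schatten $p$-norm of a matrix, that is, the $\ell^p$ norm of its singular values, and $\|M\|$ for the operator norm. It is convenient to put
\[
N_t(M)=\|M\|_{1/t}\quad(0<t\le1),\qquad N_0(M)=\|M\|.
\]
H\"older's inequality says that $N_{s+t}(MM')\le N_s(M)N_t(M')$. Conversely, by the singular value decomposition, a real matrix $c$ with $N_{s+t}(c)\le1$ is a product $c'c''$ of real matrices with $N_s(c')\le1$ and $N_t(c'')\le1$. See \cite{Bh} for these facts.

A \emph{density matrix} is a real positive semidefinite matrix $\rho$ of trace $1$. Powers and logarithms of positive semidefinite matrices are always taken on the range and are zero on the kernel. Thus $N_t(\rho^z)=1$ when $\re z=t$. The \emph{entropy} of $\rho$ is $S(\rho)=-\Tr\rho\log\rho$.

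For finite families $X=(X_i)$ and $Y=(Y_i)$ of matrices of one size, put $\langle X,Y\rangle=\sum_i\Tr X_i^TY_i$ and $|X|^2=\sum_i\|X_i\|_2^2$. The pairing is bilinear, also for complex matrices, and $|\langle X,Y\rangle|\le|X|\,|Y|$.

\section{Contractive families and corner arrays}\label{arrays}

This section concerns matrices only. All estimates are independent of the sizes of the matrices.

\begin{definition}
A family $W=(W_i)_{i\in I}$ of real matrices of one size is {\rm contractive} if $\big\|\sum_iW_i\otimes W_i\big\|\le1$. Equivalently, the map $\Psi_W(Y)=\sum_iW_iYW_i^T$ satisfies $\|\Psi_W(Y)\|_2\le\|Y\|_2$ for all complex matrices $Y$.
\end{definition}

Contractivity is preserved by transposing all the matrices and by permuting $I$. Taking $Y$ positive semidefinite of rank one shows that $\|W_i\|\le1$. For complex matrices $a,b$,
\begin{equation}\label{sandwich}
\sum_i\|aW_ib\|_2^2=\Tr\big(a^*a\,\Psi_W(bb^*)\big)\le\|a\|_4^2\,\|b\|_4^2 .
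\end{equation}

\begin{lemma}\label{canonical}
Let $(\xi_i)_{i\in I}$ be real matrices, and put $\rho=\sum_i\xi_i\xi_i^T$ and $\tau=\sum_i\xi_i^T\xi_i$. Then $W_i=\rho^{-1/4}\xi_i\tau^{-1/4}$ is a contractive family, and $\xi_i=\rho^{1/4}W_i\tau^{1/4}$.
\end{lemma}

\begin{proof}
Restricting to the ranges of $\rho$ and $\tau$, we may assume that both are invertible. Then $\Psi_W(\tau^{1/2})=\rho^{1/2}$ and $\Psi_W^*(\rho^{1/2})=\tau^{1/2}$. So $\Psi_W^*\Psi_W$ fixes $\tau^{1/2}$, and it preserves the order on Hermitian matrices. Every Hermitian $Y$ lies between $-C\tau^{1/2}$ and $C\tau^{1/2}$ for some $C$, so its orbit under $\Psi_W^*\Psi_W$ is bounded. Hermitian matrices span all matrices. Hence the self-adjoint map $\Psi_W^*\Psi_W$ has spectral radius at most $1$.
\end{proof}

An \emph{array} is a family $X=(X_{ij})_{i,j\in I}$ of matrices of one size. We fix that size for the rest of this section.

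\begin{definition}
For $0\le t\le\frac12$, let $\K_t$ be the set of arrays of the form
\[
X_{ij}=a\,W_i\,c\,W'_j\,b,
\]
where $W$ and $W'$ are contractive and $a,b,c$ are complex matrices with
\[
N_t(c)\le1,\qquad N_{1/4-t/2}(a)\le1,\qquad N_{1/4-t/2}(b)\le1 .
\]
\end{definition}

One should think of $W$ and $W'$ as two sides of a face and of $c$ as the corner between them.

A \emph{unit array} is a real array $\eta$ with $|\eta|=1$. View it as one block matrix and take its singular value decomposition:
\[
\eta_{ij}=L_iDR_j^T,\qquad \sum_iL_i^TL_i=\sum_jR_j^TR_j=1,
\]
with $D$ diagonal and positive definite. Then $D^2$ is a density matrix, and so are
\[
\rho=\sum_{i,j}\eta_{ij}\eta_{ij}^T=\sum_iL_iD^2L_i^T,\qquad
\tau=\sum_{i,j}\eta_{ij}^T\eta_{ij}=\sum_jR_jD^2R_j^T .
\]
For complex $z$ define the array
\begin{equation}\label{flow}
\eta(z)_{ij}=\rho^{-z/2}\,L_iD^{1+2z}R_j^T\,\tau^{-z/2}.
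\end{equation}
It does not depend on the choice of decomposition, and it is real for real $z$. As a function of $z$ it is entire and bounded on vertical strips.

\begin{lemma}\label{interp}
Let $\eta$ be a unit array.
\begin{enumerate}
\item[(a)] $\eta(0)=\eta$ and $\langle\eta(-z),\eta(z)\rangle=1$. If $0\le\re z\le\frac12$, then $\eta(z)\in\K_{\re z}$.
\item[(b)] If $|\re z|\le\frac12$, then $|\eta(z)|\le e^{2\ell|\re z|}$.
\item[(c)] If $0\le\re z\le\frac12$ and $X\in\K_{\re z}$, then $|\langle\eta(-z),X\rangle|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The powers of $\rho$ and $\tau$ cancel in the pairing, which leaves $\Tr D^2=1$. Lemma~\ref{canonical}, applied to $(L_iD)_i$ and to $(DR_j^T)_j$, shows that $W_i=\rho^{-1/4}L_iD^{1/2}$ and $W'_j=D^{1/2}R_j^T\tau^{-1/4}$ are contractive. Moreover,
\begin{equation}\label{flow2}
\eta(z)_{ij}=\rho^{1/4-z/2}\,W_i\,D^{2z}\,W'_j\,\tau^{1/4-z/2}.
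\end{equation}

(b) If $\re z=0$, then $|\eta(z)|=1$. If $\re z=\frac12$, then (\ref{flow2}) and H\"older's inequality give $\|\eta(z)_{ij}\|_2\le1$. If $\re z=-\frac12$, then (\ref{flow}) gives the same bound. There are $e^{2\ell}$ pairs $(i,j)$, so $|\eta(z)|\le e^\ell$ on these two lines. Now apply the three lines theorem.

(c) Write $X_{ij}=aW_icW'_jb$ as in the definition, and let $t=\re z$. If $t=0$, then
\[
|X|^2=\Tr\big(a^*a\,\Psi_W(c\,\Psi_{W'}(bb^*)\,c^*)\big)\le1,
\]
and the claim follows from (b).

Let $t=\frac12$. The block matrix $O=(L_iD^{1-2z}R_j^T)_{ij}$ has operator norm $1$. Put $a_1=\rho^{z/2}a$ and $b_1=b\tau^{z/2}$; both have Schatten $4$-norm at most $1$. Let $G$ be the block column $(a_1W_i)_i$ and $G'$ the block row $(W'_jb_1)_j$. Then
\[
\|G\|_4^2=\|G^*G\|_2=\|\Psi_W^*(a_1^*a_1)\|_2\le1,
\]
and likewise $\|G'\|_4\le1$. Hence
\[
|\langle\eta(-z),X\rangle|=|\Tr(O^TGcG')|\le\|O\|\,\|G\|_4\|c\|_2\|G'\|_4\le1 .
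\]

Let $0<t<\frac12$. Define $X(\zeta)$ by raising the singular values of $c$ to the power $\zeta/t$, and those of $a$ and $b$ to the power $(1-2\zeta)/(1-2t)$. Then $X(t)=X$, and $X(\zeta)\in\K_{\re\zeta}$ for $0\le\re\zeta\le\frac12$. The function $\zeta\mapsto\langle\eta(t-z-\zeta),X(\zeta)\rangle$ is analytic and bounded on this strip. By the two cases above, its modulus is at most $1$ on both edges. So the same holds at $\zeta=t$.
\end{proof}

\begin{lemma}\label{onto}
Every real array has the form $\mu\,\eta(\frac14)$, with $\mu\ge0$ and $\eta$ a unit array.
\end{lemma}

\begin{proof}
The map $\eta\mapsto\eta(\frac14)$ is odd, and it does not vanish by Lemma~\ref{interp}(a). An odd continuous map from a sphere to itself is onto, by the Borsuk--Ulam theorem. So it suffices to prove continuity.

The array $\zeta_{ij}=L_iD^{3/2}R_j^T$ is continuous in $\eta$, since as a block matrix it equals $(\eta\eta^T)^{1/4}\eta$. Hence, for $\epsilon>0$, the array $(\rho+\epsilon)^{-1/8}\zeta_{ij}(\tau+\epsilon)^{-1/8}$ is continuous in $\eta$. We check that it converges uniformly to $\eta(\frac14)=(\rho^{-1/8}\zeta_{ij}\tau^{-1/8})$ as $\epsilon\to0$.

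Since $\|D\|\le1$, we have $\sum\zeta_{ij}\zeta_{ij}^T\le\rho$ and $\sum\zeta_{ij}^T\zeta_{ij}\le\tau$. Work in orthonormal eigenbases of $\rho$ and $\tau$. An entry of $\zeta_{ij}$ whose row and column have eigenvalues $x$ and $y$ has modulus at most $\min(x,y)^{1/2}$. So the corresponding entries of both arrays have modulus at most $\min(x,y)^{1/4}$. For each $\gamma>0$, the entries with $\min(x,y)\ge\gamma$ converge uniformly, and the others are at most $\gamma^{1/4}$.
\end{proof}

For a unit array $\eta$, define
\[
\Delta(\eta)=S(D^2)-\tfrac12S(\rho)-\tfrac12S(\tau).
\]

\begin{lemma}\label{delta}
Let $\eta$ and $\eta'$ be unit arrays.
\begin{enumerate}
\item[(a)] For real $\theta$ with $|\theta|\le1/(100\ell)$,
\[
\big\langle\eta(-\tfrac14-\theta),\eta(\tfrac14)\big\rangle\ge\exp\big(\theta\Delta(\eta)-500\ell^2\theta^2\big).
\]
\item[(b)] $|\Delta(\eta)-\Delta(\eta')|\le18\ell\,|\eta-\eta'|$.
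\end{enumerate}
\end{lemma}

\begin{proof}
(a) Call the left side $m(\theta)$. It is entire, and $m(0)=1$. Differentiating (\ref{flow}) and using $\sum_iL_i^TL_i=\sum_jR_j^TR_j=1$ gives
\[
m'(0)=\tfrac12\sum_i\Tr\big(L_iD^2L_i^T\log\rho\big)+\tfrac12\sum_j\Tr\big(R_jD^2R_j^T\log\tau\big)-\Tr\big(D^2\log D^2\big),
\]
which is $\Delta(\eta)$.

By Lemma~\ref{interp}, $|m|\le1$ when $\re\theta=0$, and $|m|\le e^{3\ell/2}$ when $\re\theta=\pm\frac14$. By the three lines theorem, $|m|\le e$ on the disc $|\theta|\le1/(6\ell)$. So the $k$th Taylor coefficient of $m$ has modulus at most $e(6\ell)^k$. For $|\theta|\le1/(100\ell)$, summing the geometric series gives
\[
|m(\theta)-1|\le18\ell|\theta|,\qquad |m(\theta)-1-\theta\Delta(\eta)|\le105\ell^2\theta^2 .
\]
The claim follows from $\log(1+x)\ge x-x^2$ for $|x|\le\frac12$.

(b) Join the two arrays by a great circle arc of length at most $\frac\pi2|\eta-\eta'|$. The function $\Delta$ is continuous on this arc. The ranks of $D$, $\rho$ and $\tau$ are constant on it, apart from finitely many points. At any other point $\xi$, the derivative of $\Delta$ along the unit tangent $v$ is $-2\langle v,h\rangle$, where, in terms of the matrices belonging to $\xi$,
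\[
h_{ij}=L_iD(\log D^2)R_j^T-\tfrac12(\log\rho)\,\xi_{ij}-\tfrac12\,\xi_{ij}\log\tau .
\]
This array $h$ is the derivative of $\xi(z)$ at $z=0$. Lemma~\ref{interp}(b) and Cauchy's estimate on the disc $|z|\le1/(2\ell)$ give $|h|\le2e\ell$. Finally, $2\pi e<18$.
\end{proof}

We can now prove the central estimate. The important point is that there is no term linear in $\theta$.

\begin{proposition}\label{quadratic}
Let $B$ be a positive semidefinite symmetric bilinear form on real arrays. Suppose that $B(\eta(\frac14),\eta(\frac14))\le1$ for every unit array $\eta$. If $|\theta|\le1/(100\ell)$, then all real arrays $X\in\K_{1/4+\theta}$ and $X'\in\K_{1/4-\theta}$ satisfy
\[
B(X,X')\le\exp(2000\ell^2\theta^2).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{onto}, write $X=\mu\eta(\frac14)$ and $X'=\mu'\eta'(\frac14)$. Put $r=|\eta-\eta'|$. Lemma~\ref{interp}(c) gives
\[
\mu\big\langle\eta(-\tfrac14-\theta),\eta(\tfrac14)\big\rangle\le1,\qquad
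\mu'\big\langle\eta'(-\tfrac14+\theta),\eta'(\tfrac14)\big\rangle\le1 .
\]
Hence, by Lemma~\ref{delta},
\begin{equation}\label{gain}
\mu\mu'\le\exp\big(18\ell|\theta|\,r+1000\ell^2\theta^2\big).
\end{equation}

Use Lemma~\ref{onto} again to write $\eta(\frac14)+\eta'(\frac14)=\nu\,\xi(\frac14)$, with $\nu\ge0$ and $\xi$ a unit array. Since $B$ is positive semidefinite, $4B(Y,Y')\le B(Y+Y',Y+Y')$ for all real $Y,Y'$. Therefore
\[
4B\big(\eta(\tfrac14),\eta'(\tfrac14)\big)\le\nu^2 .
\]
Put $f(z)=\langle\xi(-z),\eta(z)\rangle$ and $g(z)=\langle\xi(-z),\eta'(z)\rangle$. By Lemma~\ref{interp}(a), $\nu=f(\frac14)+g(\frac14)$.

Lemma~\ref{interp}(c) gives $|f|\le1$ for $0\le\re z\le\frac12$. Exchanging the roles of $\xi$ and $\eta$ gives the same bound for $-\frac12\le\re z\le0$. So $1-\re f$ is a nonnegative harmonic function on the disc $|z|<\frac12$. Harnack's inequality yields
\[
1-f(\tfrac14)\ge\tfrac13\big(1-f(0)\big)=\tfrac16|\xi-\eta|^2 .
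\]
The same argument applies to $g$. Since $|\xi-\eta|^2+|\xi-\eta'|^2\ge r^2/2$, we get $\nu\le2-r^2/12$. Thus
\begin{equation}\label{loss}
B\big(\eta(\tfrac14),\eta'(\tfrac14)\big)\le(1-r^2/24)^2\le e^{-r^2/12}.
\end{equation}
Combine (\ref{gain}) and (\ref{loss}), and note that $18\ell|\theta|r-r^2/12\le972\ell^2\theta^2$.
\end{proof}

\section{A H\"older inequality around one face}\label{face}

From now on all matrices are real, and we write $W_{ab}$ for the member of a family indexed by $(a,b)\in I$.

\begin{definition}
A {\rm frame} consists of four contractive families $W^1,\dots,W^4$ and four {\rm corner matrices} $c_1,\dots,c_4$, of any sizes for which the following product is defined and square. Its {\rm value} is
\[
\F=\sum_{s\in\A^4}\omega(s_1,s_2,s_3,s_4)\,
\Tr\big(c_1W^1_{s_1s_2}\,c_2W^2_{s_2s_3}\,c_3W^3_{s_3s_4}\,c_4W^4_{s_4s_1}\big).
\]
\end{definition}

The value is unchanged when the labels $1,2,3,4$ are permuted cyclically. Our first bound comes from reflection in the axes.

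\begin{lemma}\label{base}
If $\|c_k\|_4\le1$ for all $k$, then $\F\le e^P$.
\end{lemma}

\begin{proof}
Put $u_{ab}=(c_4W^4_{ba}c_1)^T$ and $v_{ab}=c_2W^2_{ab}c_3$. By (\ref{sandwich}), $|u|\le1$ and $|v|\le1$. We have $\F=\langle u,\T v\rangle$, where $\T$ is the linear map
\[
(\T v)_{ab}=\sum_{a',b'}\omega(a,a',b',b)\,W^1_{aa'}\,v_{a'b'}\,W^3_{b'b}.
\]
So it suffices to show that $\|\T\|\le e^P$.

The map $Y\mapsto MYM'$ has trace $\Tr M\cdot\Tr M'$. Using this and the symmetry $\omega(a,a',b',b)=\omega(a',a,b,b')$, we find
\[
\Tr(\T\T^*)^k=\sum_{x,y\in\A^{\zz/2k\zz}}\psi(x)\,V_{2k}(x,y)\,\varphi(y),
\]
where
\[
\psi(x)=\Tr\big(W^1_{x_1x_2}(W^1_{x_3x_2})^T\,W^1_{x_3x_4}(W^1_{x_5x_4})^T\cdots W^1_{x_{2k-1}x_{2k}}(W^1_{x_1x_{2k}})^T\big),
\]
and $\varphi$ is defined in the same way from the family $((W^3_{ba})^T)_{ab}$.

Let $H=\sum_iW^1_i\otimes W^1_i$. Enlarging the sum to all sequences in $I^{2k}$ gives
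\[
\sum_x\psi(x)^2\le\sum_{i_1,\dots,i_{2k}}\Big(\Tr\big(W^1_{i_1}(W^1_{i_2})^T\cdots(W^1_{i_{2k}})^T\big)\Big)^2=\Tr(HH^T)^k .
\]
This is bounded in $k$, because $\|H\|\le1$. The same is true for $\varphi$. Hence $\|\T\|^{2k}\le C\lambda_{2k}$ with $C$ independent of $k$. Take roots and apply Proposition~\ref{easy}.
\end{proof}

Reflection in a diagonal now lets us vary the exponents.

\begin{theorem}\label{frame}
Let $|\theta|\le1/(100\ell)$. Suppose that two opposite corner matrices $c,c'$ of a frame satisfy $N_{1/4+\theta}(c)\le1$ and $N_{1/4-\theta}(c')\le1$, and that the other two have Schatten $4$-norm at most $1$. Then
\[
\F\le\exp(P+2000\ell^2\theta^2).
\]
\end{theorem}

\begin{proof}
After a cyclic relabeling, $c=c_2$ and $c'=c_4$. For real arrays define
\[
B(X,X')=e^{-P}\sum_{s\in\A^4}\omega(s_1,s_2,s_3,s_4)\,
\Tr\big(X_{s_1s_2,\,s_2s_3}\,(X'_{s_1s_4,\,s_4s_3})^T\big).
\]
Then $B(X,X')=e^{-P}\langle\Gamma X,\Gamma X'\rangle$, where
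\[
(\Gamma X)_{s_1s_3}=\sum_{s\in\A}\sqrt{w(s_1,s)\,w(s,s_3)}\;X_{s_1s,\,ss_3}.
\]
So $B$ is symmetric and positive semidefinite. This is the step which needs the same matrix $w$ on horizontal and vertical edges.

Let $\eta$ be a unit array. By (\ref{flow2}), $e^PB(\eta(\frac14),\eta(\frac14))$ is the value of a frame whose corner matrices are $\rho^{1/4}$, $D^{1/2}$, $\tau^{1/4}$ and $D^{1/2}$. Each of these has Schatten $4$-norm $1$. By Lemma~\ref{base}, $B$ satisfies the hypothesis of Proposition~\ref{quadratic}.

Now factor $c_1=a'a$ and $c_3=bb'$, with $N_{1/8-\theta/2}\le1$ on $a$ and $b$, and $N_{1/8+\theta/2}\le1$ on $a'$ and $b'$. Define
\[
X_{ij}=aW^1_ic_2W^2_jb,\qquad
X'_{ss',\,tt'}=\big(b'\,W^3_{t't}\,c_4\,W^4_{s's}\,a'\big)^T .
\]
Then $X\in\K_{1/4+\theta}$, $X'\in\K_{1/4-\theta}$ and $\F=e^PB(X,X')$. Proposition~\ref{quadratic} completes the proof.
\end{proof}

\section{Pressure on cylinders}\label{pressure}

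To apply Theorem~\ref{frame} along a row of faces, we use the following version of the canonical form of a matrix product state \cite{Vi}.

\begin{lemma}\label{mps}
Let $\sigma$ be a density matrix on $\rr^{I^m}$. There are contractive families $W^1,\dots,W^m$ such that row $(i_1,\dots,i_m)$ of $\sigma^{1/4}$ is $W^1_{i_1}\cdots W^m_{i_m}$.
\end{lemma}

\begin{proof}
Let $\sigma_j$ be the partial trace of $\sigma$ over the last $m-j$ coordinates, so that $\sigma_0=1$ and $\sigma_m=\sigma$. Let $e_i$ be the standard basis of $\rr^I$, and put $\xi_i=(1\otimes e_i^T)\sigma_j^{1/2}$. Then $\sum_i\xi_i\xi_i^T=\sigma_{j-1}$ and $\sum_i\xi_i^T\xi_i=\sigma_j$. Lemma~\ref{canonical} gives a contractive family $W^j$ with $\sigma_{j-1}^{1/4}W^j_i=(1\otimes e_i^T)\sigma_j^{1/4}$. The claim follows by induction on $j$.
\end{proof}

\begin{theorem}\label{cylinder}
For every isotropic n.n. interaction on $q$ letters and every even $n\ge2$,
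\[
0\le\log\lambda_n-nP\le\frac{8000(\log q)^2}{n}.
\]
\end{theorem}

\begin{proof}
The lower bound is in Proposition~\ref{easy}. Let $m$ be even, and let $U$ be the transfer matrix of an open row of $m$ faces:
\[
U(x,y)=\prod_{j=1}^m\omega(x_{j-1},x_j,y_j,y_{j-1}),\qquad x,y\in\A^{[0,m]}.
\]
It is symmetric and nonzero. The partition function of the cylinder $[0,m]\times\zz/n\zz$ can be computed in either direction. This gives $\Tr U^n=\langle\mathbf 1,V_n^m\mathbf 1\rangle$, where $\mathbf 1$ is the vector of ones. The matrix $V_n^m$ is positive semidefinite, and a nonnegative unit Perron vector has inner product at least $1$ with $\mathbf 1$. Hence
\begin{equation}\label{turn}
\lambda_n^m\le\Tr U^n=\|U\|_n^n .
\end{equation}

Suppose first that $n\ge100\ell$. Put $\theta=1/n$ and $\kappa=\exp(P+2000\ell^2\theta^2)$. We will show that
\begin{equation}\label{schatten}
\|U\|_n\le q^2\kappa^m .
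\end{equation}

Identify $x\in\A^{[0,m]}$ with the sequence of pairs $(x_{j-1},x_j)$ in $I^m$, and extend $U$ by zero to a matrix indexed by $I^m$. Let $\sigma=U^n/\Tr U^n$, and let $J$ be the sign of $U$. Then
\[
\|U\|_n=\Tr\big(UJ\sigma^{1-\theta}\big)=\Tr\big(U\sigma^{1/4}M\sigma^{1/4}\big),\qquad M=\sigma^{1/4-\theta}J\sigma^{1/4}.
\]
Take $W^1,\dots,W^m$ from Lemma~\ref{mps}. Define families $u^m,u^{m-1},\dots,u^0$ by $u^m_{ab}=M$ and
\[
u^{j-1}_{ab}=\sum_{a',b'}\omega(a,a',b',b)\,W^j_{aa'}\,u^j_{a'b'}\,(W^j_{bb'})^T .
\]
The $u^0_{ab}$ are scalars, and $\|U\|_n=\sum_{a,b}u^0_{ab}$. In particular, none of these families is zero.

Say that a family $u$ has \emph{left size} at most $\mu$ if $u_i=\mu\,c\,W_i\,c'$, where $W$ is contractive, $N_{1/4-\theta}(c)\le1$ and $N_{1/4}(c')\le1$. Define \emph{right size} in the same way, with the two exponents exchanged. The constant family $(J/q)_{i\in I}$ is contractive, so $u^m$ has left size at most $q$.

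We claim that if $u^j$ has left size at most $\mu$, then $u=u^{j-1}$ has right size at most $\kappa\mu$. Let $G=\sum_iu_i^Tu_i$. Choose $\nu>0$ so that $\tau=(G/\nu^2)^{1/(1-2\theta)}$ has trace $1$, and put $\xi_i=\nu^{-1}u_i\tau^\theta$. Then $\sum_i\xi_i^T\xi_i=\tau$. By Lemma~\ref{canonical}, there are a density matrix $\rho$ and a contractive family $W$ with
\[
u_i=\nu\,\rho^{1/4}W_i\,\tau^{1/4-\theta}.
\]
So $u$ has right size at most $\nu$. The family $v_i=\xi_i\tau^\theta=\rho^{1/4}W_i\tau^{1/4+\theta}$ satisfies $\langle v,u\rangle=\nu$. On the other hand, write $u^j_i=\mu\,c\,W'_ic'$ as in the definition of left size. Then
\[
\langle v,u\rangle=\mu\sum_{a,a',b',b}\omega(a,a',b',b)\,
\Tr\big(\rho^{1/4}\,W^j_{aa'}\,c\,W'_{a'b'}\,c'\,(W^j_{bb'})^T\,\tau^{1/4+\theta}\,W_{ab}^T\big).
\]
The sum is the value of a frame with corner matrices $\rho^{1/4}$, $c$, $c'$ and $\tau^{1/4+\theta}$. The corners $c$ and $\tau^{1/4+\theta}$ are opposite. So Theorem~\ref{frame} gives $\nu\le\kappa\mu$, which proves the claim.

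The recursion is unchanged when $u_{ab}$ is replaced by $u_{ba}^T$. Hence the claim also holds with left and right exchanged. After $m$ steps, $u^0$ has left size at most $q\kappa^m$. In that representation the outer factors are a row and a column, so all their Schatten norms agree. Now (\ref{sandwich}) gives $|u^0|\le q\kappa^m$, and the Cauchy--Schwarz inequality gives (\ref{schatten}).

Combining (\ref{turn}) with (\ref{schatten}) and letting $m\to\infty$, we obtain
\[
\log\lambda_n\le n\log\kappa=nP+2000\ell^2/n .
\]
This is the required bound, since $\ell=2\log q$.

Suppose now that $n<100\ell$. For every large even $n'$ we have $\|U\|_n^n\le q^{m+1}\|U\|_{n'}^n$. Apply (\ref{schatten}) with $n'$ in place of $n$, and let $m\to\infty$ and then $n'\to\infty$. This gives $\log\lambda_n\le nP+\log q$, and $\log q\le50\ell^2/n$.
\end{proof}

Successive differences of strip pressures are the approximants used in \cite{Pa,MP}. For cylinders, they converge with no mixing assumption and at a universal rate. That they are lower bounds is classical; compare \cite{CW,Fr}.

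\begin{corollary}\label{differences}
There is an absolute constant $C$ such that, for every isotropic n.n. interaction on $q$ letters and every even $n\ge2$,
\[
0\le P-\tfrac12\big(\log\lambda_{n+2}-\log\lambda_n\big)\le C(\log q)^2/n^2 .
\]
\end{corollary}

\begin{proof}
The function $n\mapsto\log\Tr V_m^n=\log Z(m,n)$ is convex on the positive even integers. Dividing by $m$ and letting $m\to\infty$ through even values shows that $f(n)=\log\lambda_n-nP$ is convex there too. By Theorem~\ref{cylinder}, $f$ is nonnegative and tends to $0$, so it is nonincreasing. For $n\ge4$, choose an even $k\in[n/4,n/2]$. Then
\[
0\le\frac{f(n)-f(n+2)}2\le\frac{f(k)-f(n)}{n-k}\le\frac{2f(k)}n .
\]
Now apply Theorem~\ref{cylinder} to $f(k)$. For $n=2$, use $f(2)-f(4)\le f(2)$.
\end{proof}

\section{Computability}\label{computability}

Theorem~\ref{cylinder} by itself gives an algorithm which runs in time exponential in $\epsilon^{-1/2}$. To reach polynomial time, we use it to show that the partition functions $Q_{a,b}$ can be compressed at every scale.

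In this section the input consists of the set $\E$ and the numbers $e^{-\Phi(a)}$ and $e^{-\Phi(a,b)}$, which are assumed to be rational. We let $s\ge q$ be its length in bits.

\begin{theorem}\label{algorithm}
There are deterministic algorithms which, given an isotropic n.n. interaction on $q$ letters and a rational $\epsilon\in(0,1)$, compute
\begin{enumerate}
\item[(a)] the pressure $P$ to within $\epsilon$, in time $s^{O(1)}(q/\epsilon)^{O(\log^2q)}$;
\item[(b)] $\log Z(n,n)$ to within $\epsilon$, for any given power of two $n\ge4$, in time $(s/\epsilon)^{O(1)}n^{O(\log^2q)}$.
\end{enumerate}
All implied constants are absolute.
\end{theorem}

We first set up some notation. A \emph{tile} is a real tensor $T(l,r,t,b)$ with four indices, called left, right, top and bottom. Each index labels an orthonormal basis of a Euclidean space. For $j=(t,b)$, let $T_j$ be the matrix $T(\cdot,\cdot,t,b)$. Let $\widehat T$ be the matrix with rows indexed by $(l,r)$ and columns by $(t,b)$. Define
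\[
|T|=\|\widehat T\|_2,\qquad \tn T=\|\widehat T\|_4,\qquad \R(T)=\sum_jT_j\otimes T_j .
\]
The first two are norms, and $\tn T\le|T|$. Both are unchanged by isometric embeddings of the four index spaces. They are also unchanged by the \emph{flip}, which exchanges $(l,r)$ with $(t,b)$. The matrices $\widehat T\widehat T^{\,T}$ and $\R(T)$ have the same entries in different positions, so
\[
\tn T^2=\|\R(T)\|_2 .
\]

If $T$ and $T'$ have the same right index space, define the tile $T*T'$ by $(T*T')_{(j,j')}=T_j(T'_{j'})^T$. Its top index is the pair $(t,t')$ and its bottom index is the pair $(b,b')$. Then $\R(T*T')=\R(T)\R(T')^T$. Consequently,
\begin{equation}\label{product}
\max\big(\tn{T*T'},\,\tn{T'*T}\big)\le\|\R(T)\|^{1/2}\,\tn{T'}\le\tn T\,\tn{T'} .
\end{equation}
The Cauchy--Schwarz inequality gives
\[
\Big|\sum_j\Tr\big(Y^TT_jY'T_j^T\big)\Big|^2\le\sum_j\|T_j^TY\|_2^2\cdot\sum_j\|Y'T_j^T\|_2^2
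\]
for all matrices $Y,Y'$, and therefore
\begin{equation}\label{opnorm}
\|\R(T)\|\le\Big\|\sum_jT_jT_j^T\Big\|^{1/2}\,|T| .
\end{equation}

We regard $Q_{a,b}$ as a tile. Its indices are the words along the four sides, read upward or to the right, and an entry is zero if two words disagree at a corner. The flip of $Q_{a,b}$ is $Q_{b,a}$. The tile $Q_{a,b}*Q_{a,b}$ joins a rectangle to its mirror image. So it equals $Q_{2a,b}$, up to isometric embeddings of the top and bottom index spaces.

Similarly, $\R(Q_{a,b})$ joins a rectangle to its mirror image along both the top and the bottom, which forms a cylinder. A pair of words of length $b+1$ with the same first and last letters is a cyclic word of length $2b$. Under this identification, $\R(Q_{a,b})$ is $V_{2b}^a$ extended by zero. Hence
\begin{equation}\label{identify}
\|\R(Q_{a,b})\|=\lambda_{2b}^a,\qquad \tn{Q_{a,b}}^4=Z(2a,2b),\qquad |Q_{a,b}|^2=\langle e,V_{2b}^a\,e\rangle,
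\end{equation}
where $e$ is the indicator of the $q^{b+1}$ pairs of equal words.

Put $Q^0=Q_{2,2}$, and let $Q^{k+1}$ be the flip of $Q^k*Q^k$. Up to isometric embeddings, $Q^k=Q_{a_k,b_k}$, where $(a_k,b_k)$ runs through $(2,2),(2,4),(4,4),(4,8),\dots$. Define
\[
G^k=e^{-a_kb_kP}Q^k,\qquad K=\exp\big(2000(\log q)^2\big).
\]
Then $G^{k+1}$ is the flip of $G^k*G^k$.

\begin{lemma}\label{tiles}
For all $k\ge0$ we have $\|\R(G^k)\|\le K^2$ and $1\le\tn{G^k}\le|G^k|\le q^{3/2}K^{k+1}$.
\end{lemma}

\begin{proof}
The first bound follows from (\ref{identify}) and Theorem~\ref{cylinder}, because $a_k\le b_k$. The bound $\tn{G^k}\ge1$ follows from Proposition~\ref{easy}. For even $a$ the matrix $V_{2b}^a$ is positive semidefinite, so
\[
|Q_{2a,b}|^2=\langle e,V_{2b}^{2a}e\rangle\le\lambda_{2b}^a\,|Q_{a,b}|^2 .
\]
Thus $|G^{k+1}|\le K|G^k|$. Finally, $|G^0|^2\le q^3K^2$ by (\ref{identify}).
\end{proof}

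\begin{proof}[Proof of Theorem~\ref{algorithm}]
We begin with (b). Let $N=2\log_2n-4$, so that $\tn{Q^N}^4=Z(n,n)$. Put
\[
M=q^{3/2}K^{N+1},\quad \gamma=\frac{\epsilon}{16(6K)^N},\quad
r=\big\lceil(M/\gamma)^4\big\rceil,\quad \chi=\big\lceil r(8M^2/\gamma)^4\big\rceil .
\]
Start from $T^0=Q^0$. Given $T=T^k$, compute $T^{k+1}$ as follows.
\begin{enumerate}
\item Keep the $r$ largest singular values of $\widehat T$ and discard the rest. Call the resulting tile $T'$.
\item Let $\Pi$ be the orthogonal projection onto the span of $\chi$ leading eigenvectors of $\sum_jT'_j(T'_j)^T$, or the identity if the dimension is smaller than $\chi$. Put $T''_j=\Pi T'_j$, and use the range of $\Pi$ as the left index space of $T''$.
\item Let $T^{k+1}$ be the flip of $T''*T''$.
\end{enumerate}
The output is $4\log\tn{T^N}$.

By induction, the top and bottom index spaces of $T^k$ have dimension at most $\chi$, and the other two have dimension at most $\chi^2$. So all matrices have size polynomial in $\chi$, and $\chi=\epsilon^{-O(1)}n^{O(\log^2q)}$.

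Each index space of $T^k$ is naturally a subspace of the corresponding index space of $Q^k$, so the two tiles can be compared. Steps (1) and (2) commute with multiplication by positive scalars. For the analysis we may therefore divide $T^k$ by $e^{a_kb_kP}$. After doing so, put $\delta_k=\tn{T^k-G^k}$. Assume that $\delta_k\le1/8$, and write $G=G^k$.

By Lemma~\ref{tiles}, $\|\widehat G\|_2\le M$. So the singular values of $\widehat G$ after the $r$th are at most $M/\sqrt r$, and their $\ell^4$ norm is at most $Mr^{-1/4}\le\gamma$. Truncation gives a best approximation of rank $r$ in every Schatten norm, by the Eckart--Young--Mirsky theorem \cite{Bh}. Hence $\tn{T-T'}\le\delta_k+\gamma$, and
\[
\tn{T'-G}\le2\delta_k+\gamma\le1 .
\]
In particular, $\tn{T'}\le2M$. Since $\widehat{T'}$ has rank at most $r$, we also get $|T'|\le2Mr^{1/4}$.

Expand $T'*T'$ using $T'=G+(T'-G)$. By (\ref{product}) and Lemma~\ref{tiles},
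\[
\tn{T'*T'-G*G}\le2K\tn{T'-G}+\tn{T'-G}^2\le3K(2\delta_k+\gamma).
\]

Next let $E=T'-T''$. The choice of $\Pi$ gives $\|\sum_jE_jE_j^T\|\le|T'|^2/\chi$. Also $|E|\le|T'|$ and $\tn{T''}\le\tn{T'}$. By (\ref{opnorm}), $\|\R(E)\|^{1/2}\le|T'|\chi^{-1/4}$. Since $T'*T'-T''*T''=E*T'+T''*E$, inequality (\ref{product}) gives
\[
\tn{T'*T'-T''*T''}\le2|T'|\,\chi^{-1/4}\,\tn{T'}\le8M^2(r/\chi)^{1/4}\le\gamma .
\]

We allow a further error of $\gamma$ for rounding, both in $T^0$ and at each stage. Then $\delta_0\le\gamma$ and
\[
\delta_{k+1}+\gamma\le3K(2\delta_k+\gamma)+3\gamma\le6K(\delta_k+\gamma).
\]
So $\delta_k\le2(6K)^k\gamma\le\epsilon/8$ for all $k\le N$, which also justifies the assumption made above. Since $\tn{G^N}\ge1$, the output is within $\epsilon$ of $\log Z(n,n)$.

It remains to justify the allowance for rounding. The entries of $Q^0$ are sums of products of roots of the input weights, so they can be computed to any relative precision in polynomial time. Each of steps (1) and (2) projects onto leading eigenvectors of a positive semidefinite matrix $H$; in step (1), $H=\widehat T\widehat T^{\,T}$. The errors of these steps depend only on the Frobenius norm and the operator norm, respectively, of $(1-\Pi)H(1-\Pi)$, where $\Pi$ is the projection used. Jacobi's method \cite{GVL} finds $p$ bits of an orthogonal matrix which diagonalizes some $H'$ with $\|H-H'\|_2\le2^{-p}\|H\|_2$, in time polynomial in $p$ and the size of $H$. Using the eigenvectors of $H'$ increases those two norms by at most $2\|H-H'\|_2$. Thus floating-point arithmetic with $O(\log\chi)$ significant bits suffices. This proves (b).

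For (a), Lemma~\ref{tiles} shows that
\[
0\le\log Z(n,n)-n^2P=4\log\tn{G^N}\le4\log M\le C(\log q)^2\log n,
\]
with $C$ absolute. Take $n$ to be the least power of two which is at least $4$ and at least $2C(\log q)^2/\epsilon$. Apply (b) and divide by $n^2$.
\end{proof}

Following \cite{MP}, call a real number \emph{$\{r_n\}$-computable} if it can be approximated to within $2^{-n}$ in fewer than $r_n$ steps for all large $n$. The next corollary has the same conclusion as the computability theorem of \cite{MP}. It assumes isotropy in place of both strong irreducibility and the percolation condition.

\begin{corollary}\label{real}
Let $\Phi$ be an isotropic n.n. interaction whose values are $\{r_n\}$-computable. Then $P$ is $\{J^n+Br_{Cn}\}$-computable for some constants $B$, $C$ and $J$. In particular, the topological entropy of every $\zz^2$ hom-shift is computable in polynomial time.
\end{corollary}

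\begin{proof}
Changing each value of $\Phi$ by at most $\epsilon$ changes $P$ by at most $3\epsilon$. So we may replace the numbers $e^{-\Phi}$ by rationals with $O(n)$ bits and apply Theorem~\ref{algorithm}(a).
\end{proof}

We can also recover measure-theoretic entropies.

\begin{corollary}
Let $\Phi$ be an isotropic n.n. interaction. For Lebesgue almost every $\beta>0$, all equilibrium states of $\beta\Phi$ have the same entropy, and this entropy is computable in polynomial time from the binary expansions of $\beta$ and of the values of $\Phi$.
\end{corollary}

\begin{proof}
The pressure $p(\beta)$ of $\beta\Phi$ is convex in $\beta$. So for almost every $\beta$ we have $p(\beta+h)=p(\beta)+hp'(\beta)+O(h^2)$ as $h\to0$. At such a point, the variational principle shows that every equilibrium state has entropy $p(\beta)-\beta p'(\beta)$. Computing $p(\beta)$ and $p(\beta+\epsilon)$ to within $\epsilon^2$ gives this number with error $O(\epsilon)$, where the constant may depend on $\beta$.
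\end{proof}

\section{Examples}\label{examples}

Isotropy can be read off from the definition of a model, so there are no parameter ranges to determine.

\medskip
1. \emph{The examples of \cite{MP}.} The hard-core model with activity $a$ has $w(0,0)=1$, $w(0,1)=w(1,0)=a^{1/4}$ and $w(1,1)=0$. It was treated in \cite{MP} for $a<p_c/(1-p_c)$, where $p_c$ is the site percolation threshold of $\zz^2$. The Ising antiferromagnet was treated under a similar restriction on its temperature and field, and the shift of proper $k$-colorings for $k\ge12$. Our results apply to all activities, temperatures and fields, and to all $k\ge2$.

\medskip
2. \emph{Larger alphabets.} The results apply, at all parameter values, to ferromagnetic and antiferromagnetic Potts models in arbitrary constant fields. They also apply to the clock, Ashkin--Teller, Blume--Emery--Griffiths and multi-type Widom--Rowlinson models, and to weighted homomorphisms from $\zz^2$ to any finite graph. These families include models with no known monotonicity, and models which are expected to be critical on an open set of temperatures.

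\medskip
3. \emph{The rate in Theorem~\ref{cylinder} is optimal.} For the critical Ising model, Onsager's solution gives $\log\lambda_n-nP\sim\pi/(12n)$; see \cite{BCN}. Taking $k$ independent copies gives an isotropic interaction on $q=2^k$ letters with $\log\lambda_n-nP\sim\pi k/(12n)$. So the factor $1/n$ cannot be improved, and $(\log q)^2$ cannot be replaced by anything of smaller order than $\log q$. We do not know whether $O(\log q)$ suffices. If it does, the exponent in Theorem~\ref{algorithm} improves to $O(\log q)$ with the same proof.

\medskip
4. \emph{Symmetry in the axes is not enough for Theorem~\ref{cylinder}.} Require horizontally adjacent letters to be equal, and impose no vertical constraint. This SFT is invariant under reflection in both axes and has entropy $0$. There are $q$ admissible cyclic rows of length $n$, and any two may be stacked. Hence $\log\lambda_n-nP=\log q$ for every $n$. We do not know whether polynomial-time approximation is always possible under this weaker symmetry, or for isotropic interactions on $\zz^d$ with $d\ge3$.

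\end{document}
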